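# The Geodesic Flow and the Laplace Spectrum Together Do Not Determine a Riemannian Metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare the geodesic flow of a closed Riemannian manifold with its Laplace spectra on functions and on forms. On every sphere of dimension $n\ge 11$ we construct a one-parameter family of isospectral metrics whose geodesic flows are conjugate by smooth symplectic maps of the whole punctured cotangent bundle. The spectrum on $p$-forms changes along the family for every $0<p<n$, so no two of the metrics are isometric. On $SU(2)^5$ the metrics and the conjugacies can be taken real analytic, and no two of the metrics are anywhere locally isometric. In every dimension $n\ge3$ we also give nonisometric analytic pairs with conjugate geodesic flows and equal spectra on forms of all degrees. This strengthens Gornet's examples, in which the spectrum on functions and the marked length spectrum agree but the spectrum on one-forms does not.

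## Section 1: Introduction

A closed Riemannian manifold $(M,g)$ carries a quantum system and a classical one. The quantum system is the Laplacian on functions. Its eigenvalues, listed with multiplicity, form the *spectrum*, and metrics with the same spectrum are called *isospectral*. The eigenvalues of the Hodge Laplacian in degree $p$ form the *$p$-form spectrum*.

The classical system is the geodesic flow. We say that two metrics on $M$ have *conjugate geodesic flows* if a homogeneous symplectic diffeomorphism of $T^*M\setminus0$ carries one norm to the other. Such a map identifies the two unit cotangent bundles, together with their contact forms and their time-parametrized flows.

The *marked length spectrum* records the lengths of the closed geodesics in each free homotopy class. It retains only a small part of the information in the flow.

This paper asks whether the spectrum and the geodesic flow, taken together, determine the metric.

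Many positive results in inverse spectral geometry pass from the spectrum to the flow, and then from the flow to the metric; see Zelditch's survey [Z2]. Guillemin and Kazhdan [GK] ruled out isospectral deformations of negatively curved surfaces in this way. Croke [C] and Otal [O] proved that these surfaces are determined by their marked length spectra.

Neither invariant suffices alone. Weinstein [W] found Zoll surfaces whose flows are conjugate to that of the round sphere. Further metrics with conjugate flows were given by Croke and Kleiner [CK], and Abbondandolo and Mazzucchelli [AM] have recently analyzed the spheres of revolution with one equator. The spectrum, however, distinguishes Weinstein's surfaces from the round sphere.

On the other side, isospectral manifolds often share much of their classical data. Eberlein [E] showed that two-step nilmanifolds with the same marked length spectrum come from the isospectral deformations of Gordon and Wilson [GW]. Gornet [Gt1] found isospectral three-step nilmanifolds with the same marked length spectrum and different one-form spectra. She later found continuous families of this kind [Gt2].

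Attempts to extend such agreement to the whole flow have met an obstruction. Kuwabara showed that some of the Gordon–Wilson families have flows that are symplectically conjugate on dense open sets (see [GM]). But Gordon and Mao [GM] and Gordon, Mao and Schueth [GMS] proved that these conjugacies cannot be made global: two-step nilmanifolds with symplectically conjugate flows are isometric. For Sunada's pairs, Zelditch [Z1] found that the operator intertwining the Laplacians belongs to a multivalued correspondence between the flows. Schueth [S2] gave isospectral manifolds of which exactly one has an integrable flow. We know of no earlier example of nonisometric closed manifolds that are isospectral and have conjugate geodesic flows.

Our main result shows that such examples occur in continuous families.

**Main Theorem** (Theorem 3.2.1 and Example I). *For every $n\ge11$ there is a smooth family of metrics $g_t$, $0\le t\le\pi/2$, on $S^n$ with the following properties. Any two are isospectral on functions and have conjugate geodesic flows. For $0<p<n$, no two have the same $p$-form spectrum.*

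**Main Example** (Example III). *There are such families on $SU(2)^5$, arbitrarily close to a bi-invariant metric, in which the metrics and the conjugacies are real analytic. For $s\ne t$, no nonempty open set with the metric $g_s$ is isometric to one with the metric $g_t$.*

Knowing the spectra on all forms as well does not restore uniqueness.

**Theorem 5.1.** *In every dimension $n\ge3$ there is a closed manifold with two nonisometric analytic metrics that have analytically conjugate geodesic flows and the same $p$-form spectrum for all $p$.*

Section 2 fixes notation and quotes two known formulas. Section 3 constructs the deformations and the conjugacies, Section 4 treats forms, and Section 5 gives the examples in Table I.

**Table I: Nonisometric Isospectral Metrics with Conjugate Geodesic Flows**

| Example | Manifold | Dimension | Type | Analytic | Same marked length spectrum | Same $p$-form spectrum, $0<p<n$ |
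|---|---|---|---|---|---|---|
| I | $S^n$ | $n\ge11$ | family | No | Yes | for no $p$ |
| II | $S^3\times$ nilmanifold | $n\ge11$ | family | Yes | Yes | for no $p$ |
| III | $SU(2)^5$ | $15$ | family | Yes | Yes | for no $p$ |
| IV | mapping torus | $n\ge3$ | pair | Yes | Yes | for all $p$ |

Isospectrality of the families is an instance of Gordon's torus method [G1], [G2]. Gordon and Schueth [GS] observed that the method allows an invariant conformal factor. Detecting a deformation by a heat invariant on forms follows Schueth [S1].

The new ingredient is the conjugacy, Theorem 3.2.3. The torus method matches the two Laplacians one weight $\mu$ at a time, using a rotation that depends on the direction of $\mu$. The corresponding classical map is therefore singular where the torus momentum vanishes. We introduce a conformal factor which lets us use a different rotation, depending on the energy as well as on $\mu$. That rotation is analytic across $\mu=0$. Treating the energy as a coupling constant is a standard device in mechanics; compare [HGDR].

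**Remark.** We do not claim that the Laplacians are intertwined by a Fourier integral operator quantizing the conjugacy. The examples also do not settle the conjugacy problem for left invariant metrics on nilmanifolds of higher step.

## Section 2: Background and Notation

### §2.1 Definitions

Let $M$ be a closed connected manifold of dimension $n$. On $T^*M$ put $\omega=\sum dp_i\wedge dq_i$, and write

$$\Xi_f=\sum_i\Big(\frac{\partial f}{\partial p_i}\frac{\partial}{\partial q_i}-\frac{\partial f}{\partial q_i}\frac{\partial}{\partial p_i}\Big),\qquad \{f,u\}=\Xi_fu .$$

Two functions *commute* if their bracket vanishes.

Functions on $M$ are pulled back to $T^*M$. A vector field $X$ is identified with the function $p\mapsto p(X)$. Then $\{X,u\}=Xu$ for $u\in C^\infty(M)$, and $\{X,Y\}=[X,Y]$.

The *Hamiltonian* of a metric $g$ is $H(p)=|p|_g^2$. A vector field is Killing exactly when it commutes with $H$. The geodesic flow is the flow of $\Xi_{\sqrt H}$ on $\{H=1\}$.

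**2.1.1 Definition.** A *conjugacy* between metrics with Hamiltonians $H$ and $H'$ is a diffeomorphism $\chi$ of $T^*M\setminus0$ such that

$$\chi^*\omega=\omega,\qquad \chi(rp)=r\chi(p)\quad(r>0),\qquad H'\circ\chi=H .$$

A conjugacy preserves the canonical one-form and intertwines the geodesic flows. It therefore matches closed geodesics of equal lengths. If it is homotopic to the identity, then corresponding closed geodesics are freely homotopic, and the marked length spectra agree.

### §2.2 Torus Bundles and Heat Invariants

Let $T$ be a torus and $\{Z_a\}$ a basis of its Lie algebra. Consider a principal $T$-bundle over a Riemannian manifold $(Q,\gamma)$, with connection forms $\theta^a$ and curvature forms $\Omega^a=d\theta^a$. Let $h=(h_{ab})$ be a positive definite matrix function on $Q$.

**2.2.1 Proposition** (see [L, §4]). *In a frame consisting of the $Z_a$ and of horizontal lifts, the Ricci tensor of $\gamma+h_{ab}\theta^a\theta^b$ is*

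$$\begin{aligned}
\operatorname{Ric}_{ab}&=\big(-\tfrac12\nabla^i\nabla_ih-\tfrac14\operatorname{tr}(h^{-1}\nabla^ih)\nabla_ih+\tfrac12\nabla^ih\,h^{-1}\nabla_ih\big)_{ab}+\tfrac14h_{ac}h_{bd}\,\Omega^c_{ij}\Omega^{d\,ij},\\
\operatorname{Ric}_{ij}&=\operatorname{Ric}^\gamma_{ij}-\tfrac12\operatorname{tr}(h^{-1}\nabla_i\nabla_jh)+\tfrac14\operatorname{tr}(h^{-1}\nabla_ih\,h^{-1}\nabla_jh)-\tfrac12h_{ab}\,\gamma^{kl}\Omega^a_{ik}\Omega^b_{jl},\\
\operatorname{Ric}_{ai}&=\tfrac12(\det h)^{-1/2}\,\nabla^j\big((\det h)^{1/2}h_{ab}\Omega^b_{ij}\big).
\end{aligned}$$

*Repeated indices are summed. The indices $i,j,k,l$ and the connection $\nabla$ refer to $\gamma$.*

**2.2.2 Theorem** (Patodi [P]). *The $p$-form spectrum determines*

$$a_2^p(g)=\frac1{360}\int_M\big(c_1\operatorname{Scal}^2+c_2|\operatorname{Ric}|^2+c_3|\operatorname{Rm}|^2\big)\,d\mathrm{vol}_g,$$

*where*

$$\begin{aligned}
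c_1&=5\tbinom np-60\tbinom{n-2}{p-1}+180\tbinom{n-4}{p-2},\\
c_2&=-2\tbinom np+180\tbinom{n-2}{p-1}-720\tbinom{n-4}{p-2},\\
c_3&=2\tbinom np-30\tbinom{n-2}{p-1}+180\tbinom{n-4}{p-2}.
\end{aligned}$$

## Section 3: The Geodesic Flow vs. the Laplace Spectrum on Functions

In Sections 3 and 4, $T$ is a four-dimensional torus with a fixed basis $Z_1,\dots,Z_4$ of its Lie algebra. The same letters denote the vector fields of an action of $T$.

### §3.1 Preliminaries

**3.1.1 Definition.** Let $SO(4)\times T$ act isometrically on a closed connected manifold $(M,\hat g)$. We call $M$ *admissible* if some nonempty invariant open set is equivariantly isometric to a product $S^3\times P$ of the following kind.

1. $S^3\subset\mathbf R^4$ is the unit sphere with the standard action of $SO(4)$.
2. $P\to B$ is a principal $T$-bundle with a connection $\theta$ and the metric $g_B+\sum_a(\theta^a)^2$.
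3. The curvature forms, viewed as skew endomorphisms of $TB$, satisfy $\Omega^a\Omega^b=0$ for $a\ne b$.
4. The functions $G_a=-\operatorname{tr}(\Omega^a\Omega^a)$ satisfy $G_1>G_3$ and $G_2>G_4$.

Conditions (3) and (4) are used only in Section 4.

**3.1.2 Notation.** Identify $\mu\in\mathbf R^4$ with $(z,w)=(\mu_1+i\mu_2,\ \mu_3+i\mu_4)\in\mathbf C^2$. The Hopf map

$$q(\mu)=\big(|z|^2-|w|^2,\ 2\operatorname{Re}z\bar w,\ 2\operatorname{Im}z\bar w\big)$$

has components $\langle S_i\mu,\mu\rangle$, where

$$S_1=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad S_2=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad S_3=\begin{pmatrix}0&i\\-i&0\end{pmatrix}.$$

We regard the $S_i$ as real symmetric $4\times4$ matrices. They are traceless, anticommute, and square to $I$.

Let $R_t$ be the rotation through the angle $t$ in the $(\mu_2,\mu_4)$-plane. For $y\in\mathbf R^3$ put

$$q_t=q\circ R_t,\qquad S_{t,i}=R_t^{\top}S_iR_t,\qquad S_t(y)=\sum_iy_iS_{t,i}.$$

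Then

$$|q_t(\mu)|=|\mu|^2,\qquad S_t(y)^2=|y|^2I,\qquad \operatorname{tr}S_t(y)=0. \tag{1}$$

**3.1.3 The metrics.** Let $M$ be admissible, and let $L$ be the Hamiltonian of $\hat g$. Choose a smooth function $\beta\not\equiv0$ of compact support on $B$, with $0\le\beta\le1$. Define

$$(x,y):M\to\mathbf R\times\mathbf R^3$$

to be $\beta$ times the projection to $S^3$ on $S^3\times P$, and zero elsewhere. This map is smooth, $SO(4)$-equivariant and $T$-invariant.

Fix $\varepsilon,\delta\in(0,1)$, and put

$$\rho=1+\varepsilon x,\qquad D=1-\delta^2|y|^2 .$$

Regard $Z=(Z_1,\dots,Z_4)$ as a map $T^*M\to\mathbf R^4$. Let $g_t$ be the metric with Hamiltonian

$$H_t=\frac{L+\delta\,\langle q_t(Z),y\rangle}{\rho}. \tag{2}$$

On $S^3\times P$ the $Z_a$ are $\hat g$-orthonormal. By (1), the matrix $I+\delta S_t(y)$ has the positive eigenvalues $1\pm\delta|y|$, each twice. So $H_t$ is positive definite, and on $S^3\times P$

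$$g_t=\rho\,\big(g_{S^3}+g_B+(k_t)_{ab}\theta^a\theta^b\big),\qquad k_t=(I+\delta S_t(y))^{-1}=\frac{I-\delta S_t(y)}{D}. \tag{3}$$

Elsewhere $g_t=\hat g$. The volume element

$$dv=\rho^{n/2}D^{-1}\,d\mathrm{vol}_{\hat g} \tag{4}$$

does not depend on $t$. It is invariant under $T$ and under the subgroup $SO(3)\subset SO(4)$ that fixes the $x$-axis.

### §3.2 Main Theorem

**3.2.1 Main Theorem.** *Let $M$ be admissible of dimension $n$, and let $g_t$ be the metrics (2). For $s,t\in[0,\pi/2]$:*

(i) *$g_s$ and $g_t$ are isospectral on functions.*

(ii) *There is a conjugacy $\chi_{s,t}$ between $g_s$ and $g_t$. It depends smoothly on $(s,t)$ and is the identity for $s=t$. It is real analytic if $\hat g$, the action and $(x,y)$ are.*

(iii) *If $s\ne t$ and $0<p<n$, then $g_s$ and $g_t$ have different $p$-form spectra.*

Part (i) is the following lemma.

**3.2.2 Lemma.** *The metrics $g_t$ are isospectral on functions.*

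Part (ii) comes from a general criterion.

**3.2.3 Theorem.** *Let $L$ be the Hamiltonian of a metric on a closed manifold $M$. Let $x,y_1,\dots,y_d$ be functions on $M$, and let $X_1,\dots,X_d$ be Killing fields with*

$$X_ix=-y_i,\qquad X_iy_j=\delta_{ij}\,x .$$

*Let $a,a':T^*M\to\mathbf R^d$ be smooth maps, quadratic on each fibre, such that*

(a) *their $2d$ components commute with one another and with $L$, $x$, the $y_j$ and the $X_i$;*

(b) *$|a|=|a'|$ at every point.*

*Let $\varepsilon>0$. Suppose that $\rho=1+\varepsilon x$ is positive and that*

$$H=\frac{L+\langle a,y\rangle}{\rho},\qquad H'=\frac{L+\langle a',y\rangle}{\rho}$$

*are positive definite. Then there is a conjugacy $\chi$ between $H$ and $H'$ that is homotopic to the identity. It depends smoothly on parameters, is analytic for analytic data, and is the identity if $a=a'$.*

We first deduce the Main Theorem from these two statements.

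*Proof of Main Theorem 3.2.1.* Part (i) is Lemma 3.2.2, and part (iii) is Corollary 4.2 below.

For (ii), let $X_i$ generate the rotations of the $(x,y_i)$-plane in $SO(4)$, for $i=1,2,3$. Take $a=\delta q_s(Z)$ and $a'=\delta q_t(Z)$. The torus is abelian, acts isometrically, preserves $(x,y)$ and commutes with $SO(4)$. Hence the functions $Z_a$ commute with one another and with $L,x,y_j,X_i$. The same is true of polynomials in the $Z_a$, which gives (a). Condition (b) follows from (1). Now apply Theorem 3.2.3. ∎

*Proof of Lemma 3.2.2.* The torus acts isometrically for every $g_t$. So $L^2(M,dv;\mathbf C)$ is the orthogonal sum of the weight spaces

$$V_\mu=\{f: Z_af=i\mu_af,\ a=1,\dots,4\},$$

and each Laplacian preserves this decomposition. By (2), the Dirichlet integral of a smooth $f\in V_\mu$ is

$$\mathcal E_t(f)=\int_M\rho^{-1}\Big(|df|^2_{\hat g}+\delta\langle q_t(\mu),y\rangle|f|^2\Big)\,dv .$$

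By (1) there is $A\in SO(3)$ with $Aq_s(\mu)=q_t(\mu)$. As a map of $M$, the rotation $A$ commutes with $T$ and preserves $\hat g$, $\rho$ and $dv$. It also satisfies $y\circ A=Ay$. Therefore $f\mapsto f\circ A^{-1}$ is a unitary map of $V_\mu$, and

$$\mathcal E_t(f\circ A^{-1})=\mathcal E_s(f).$$

By the min-max principle, the two Laplacians have the same eigenvalues on each $V_\mu$. ∎

### §3.3 Construction of the Conjugacy

*Proof of Theorem 3.2.3.* We first match the level sets of $H$ and $H'$ one at a time. We then assemble these maps into a single symplectic map.

**Step 1: a fixed energy.** Put

$$b=\tfrac12(a-a'),\qquad m=\tfrac12(a+a').$$

Condition (b) says that $\langle b,m\rangle=0$. For a number $E>0$ let

$$\begin{aligned}
K_E&=\rho\,(H-E)=L-E+\langle m,y\rangle+\langle b,y\rangle-\varepsilon Ex,\\
K'_E&=\rho\,(H'-E)=L-E+\langle m,y\rangle-\langle b,y\rangle-\varepsilon Ex .
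\end{aligned}$$

Define

$$F_E=\kappa\sum_ib_iX_i,\qquad \kappa=\kappa(b,E)=\int_0^1\frac{2\varepsilon E}{\varepsilon^2E^2+\sigma^2|b|^2}\,d\sigma . \tag{5}$$

The function $\kappa$ is analytic on all of $\mathbf R^d\times(0,\infty)$, including at $b=0$. It satisfies

$$\kappa\,|b|=2\arctan\frac{|b|}{\varepsilon E}. \tag{6}$$

By (a), and because the $X_i$ are Killing, the flow of $F_E$ conserves $L$, $a$ and $a'$. The level sets of $L$ are compact, so this flow is complete on $T^*M\setminus0$. Let $\phi_E$ be its time-one map. We claim that

$$K'_E\circ\phi_E=K_E . \tag{7}$$

The coefficients $\kappa b_i$ commute with $x$ and $y$. So along an orbit of $F_E$,

$$\dot x=-\kappa\langle b,y\rangle,\qquad \dot y=\kappa x\,b,$$

where $\kappa$, $b$ and $m$ are constant. Since $\langle b,m\rangle=0$, the quantity $\langle m,y\rangle$ is also constant.

If $b=0$ on the orbit, then $x$ and $y$ are constant and (7) holds. Otherwise put

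$$\zeta=x+i\,\frac{\langle b,y\rangle}{|b|},\qquad c=\varepsilon E+i|b| .$$

Then $\dot\zeta=i\kappa|b|\zeta$. By (6), $\phi_E$ multiplies $\zeta$ by $c/\bar c$. On the other hand,

$$K_E=L-E+\langle m,y\rangle-\operatorname{Re}(c\,\zeta),\qquad K'_E=L-E+\langle m,y\rangle-\operatorname{Re}(\bar c\,\zeta).$$

This proves (7).

**Step 2: all energies at once.** Consider the extended phase space

$$\mathcal N=(T^*M\setminus0)\times\mathbf R\times(0,\infty)\ni(p,\tau,E),\qquad \tilde\omega=\omega-dE\wedge d\tau .$$

The function $F(p,\tau,E)=F_E(p)$ has Hamiltonian vector field

$$\Xi_{F_E}-\frac{\partial F}{\partial E}\,\frac{\partial}{\partial\tau}.$$

Its flow fixes $E$, moves $p$ as in Step 1, and changes $\tau$ by an integral along that motion. It is therefore complete. Its time-one map $\Phi$ is a symplectic diffeomorphism of $\mathcal N$. By (7), $\Phi$ maps

$$\Sigma=\{E=H(p)\}\quad\text{onto}\quad\Sigma'=\{E=H'(p)\}.$$

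Define $\pi,\pi':\mathcal N\to T^*M\setminus0$ by

$$\pi(p,\tau,E)=\exp(-\tau\Xi_H)(p),\qquad \pi'(p,\tau,E)=\exp(-\tau\Xi_{H'})(p).$$

In the coordinates $(p,\tau)$ on $\Sigma$,

$$\tilde\omega|_\Sigma=\omega-dH\wedge d\tau=(\pi|_\Sigma)^*\omega . \tag{8}$$

The fibres of $\pi|_\Sigma$ are the integral curves of $\Xi_H+\partial_\tau$. By (8), they are exactly the leaves of the kernel of $\tilde\omega|_\Sigma$. The same statements hold for $\Sigma'$.

Hence $\Phi$ takes fibres of $\pi|_\Sigma$ onto fibres of $\pi'|_{\Sigma'}$. It induces a bijection $\chi$ with $\chi\circ\pi=\pi'\circ\Phi$ on $\Sigma$. Explicitly,

$$\chi(p)=\pi'\big(\Phi(p,0,H(p))\big),\qquad \chi^{-1}(p)=\pi\big(\Phi^{-1}(p,0,H'(p))\big). \tag{9}$$

So $\chi$ is a diffeomorphism, and (8) gives $\chi^*\omega=\omega$.

We have $E=H\circ\pi$ on $\Sigma$ and $E=H'\circ\pi'$ on $\Sigma'$. Since $\Phi$ preserves $E$, it follows that $H'\circ\chi=H$.

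**Step 3: the remaining properties.** Consider the dilation

$$(p,\tau,E)\mapsto(rp,\ \tau/r,\ r^2E).$$

It multiplies $b$ by $r^2$, $\kappa$ by $r^{-2}$ and $X_i$ by $r$. It therefore multiplies both $F$ and $\tilde\omega$ by $r$, and so commutes with $\Phi$. It also multiplies the covector $\pi'(p,\tau,E)$ by $r$. By (9), $\chi(rp)=r\chi(p)$.

Replacing $\Phi$ in the first formula of (9) by the time-$\sigma$ map of $F$, for $0\le\sigma\le1$, gives a homotopy from the identity to $\chi$. Smooth dependence on parameters and analyticity follow from (5), (9) and the corresponding facts about ordinary differential equations. If $a=a'$, then $F=0$ and $\chi$ is the identity. ∎

**Remark.** For the family (2), the infinitesimal statement can be checked directly. Put $a_t=\delta q_t(Z)$. Then

$$\{X_i,H_t\}=\rho^{-1}\big((a_t)_i\,x+\varepsilon H_t\,y_i\big).$$

Since $\langle\partial_ta_t,a_t\rangle=0$, we obtain

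$$\partial_tH_t=\{f_t,H_t\},\qquad f_t=\frac{\sum_i(\partial_ta_t)_i\,X_i}{\varepsilon H_t}.$$

A trivial deformation would have a generator linear in the momenta. Here the generator is a cubic polynomial divided by the energy.

## Section 4: The Geodesic Flow vs. the Spectrum on Forms

We keep the notation of §3.1. Below, "const" denotes a quantity independent of $t$.

**4.1 Theorem.** *There is a number $C>0$ such that the metrics $g_t$ satisfy*

$$\begin{aligned}
\int_M\operatorname{Scal}^2\,dv&=\text{const}+2C\cos2t,\\
\int_M|\operatorname{Ric}|^2\,dv&=\text{const}-C\cos2t,\\
\int_M|\operatorname{Rm}|^2\,dv&=\text{const}-6C\cos2t .
\end{aligned}$$

**4.2 Corollary.** *We have*

$$a_2^p(g_t)=\text{const}-\frac C3\binom{n-2}{p-1}\cos2t .$$

*Hence for $0<p<n$ the metrics $g_t$, $0\le t\le\pi/2$, have pairwise different $p$-form spectra.*

*Proof of Corollary 4.2.* In Theorem 2.2.2, $2c_1-c_2-6c_3=-120\binom{n-2}{p-1}$. ∎

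*Proof of Theorem 4.1.* The third formula follows from the first two, because $a_2^0(g_t)$ is constant by Lemma 3.2.2.

For the first two, only the part of $M$ lying over $Q_0=S^3\times\operatorname{supp}\beta$ matters. By (3), Proposition 2.2.1 applies there with

$$\gamma=\rho\,(g_{S^3}+g_B),\qquad h_t=\rho k_t=R_t^{\top}h_0R_t .$$

The integrands are $T$-invariant. We may therefore integrate over $Q_0$ against the push-forward $\nu$ of $dv$. By (4), $\nu$ is a constant multiple of $\rho^{n/2}D^{-1}$ times the product measure.

Let $J(h,\Omega)$ denote either of the two integrals over $Q_0$, computed from the formulas of Proposition 2.2.1. This expression makes sense for any $\mathbf R^4$-valued two-form $\Omega$ on $B$. The mixed Ricci components are linear in $\Omega$, and the other components have parts of degrees zero and two. Thus

$$J=J_0+J_2+J_4,$$

where $J_j$ is homogeneous of degree $j$ in $\Omega$.

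A change of basis in the Lie algebra of $T$ gives

$$J(W^{\top}hW,\Omega)=J(h,W\Omega)\qquad(W\in O(4)). \tag{10}$$

In particular $J(h_t,\Omega)=J(h_0,R_t\Omega)$, so $J_0$ does not depend on $t$.

**The terms of degree two.** Let $W$ be one of $S_1,S_2,S_3$, or complex conjugation on $\mathbf C^2$. Then $W^{\top}S_iW=\pm S_i$ for each $i$. So $W^{\top}h_0W$ is the pull-back of $h_0$ by a map of $Q_0$ that changes the signs of some of the last three coordinates of $S^3$. This map preserves $\gamma$, $\nu$ and all forms on $B$. By (10),

$$J_2(h_0,W\Omega)=J_2(h_0,\Omega)\qquad\text{for every }\Omega .$$

Let $\mathcal B$ be the symmetric bilinear form of $J_2(h_0,\cdot)$, and fix two-forms $\eta,\eta'$ on $B$. The matrix of the bilinear form

$$(u,u')\mapsto\mathcal B(u\otimes\eta,\ u'\otimes\eta')$$

on $\mathbf R^4$ commutes with the four maps $W$. The $S_i$ generate $M_2(\mathbf C)$ as a real algebra, so this matrix is a complex scalar. It also commutes with conjugation, so it is a real scalar.

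Hence $J_2(h_0,\cdot)$ is invariant under all of $O(4)$. In particular, $J_2$ does not depend on $t$.

**The terms of degree four.** Write $k=k_t$ and $G=\operatorname{diag}(G_1,\dots,G_4)$. By Proposition 2.2.1 and Definition 3.1.1(3), the parts of degree four are

$$\begin{aligned}
\operatorname{Scal}^2:&\quad \frac1{16\rho^2}(\operatorname{tr}kG)^2,\\
|\operatorname{Ric}|^2:&\quad \frac1{16\rho^2}\operatorname{tr}(kGkG)+\frac1{4\rho^2}\sum_ak_{aa}^2\operatorname{tr}\big((\Omega^a)^4\big).
\end{aligned}$$

The measure $\nu$ and the functions $\rho$ and $D$ are $SO(3)$-invariant, so we may first average over $SO(3)$. This replaces $y_i$ by $0$ and $y_iy_j$ by $\frac13|y|^2\delta_{ij}$.

Let $e_1,\dots,e_4$ be the standard basis of $\mathbf R^4$. By (3) and (1), the average of $k_{aa}^2$ is

$$D^{-2}\big(1+\tfrac13\delta^2|y|^2|q_t(e_a)|^2\big)=D^{-2}\big(1+\tfrac13\delta^2|y|^2\big),$$

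which does not depend on $t$. The averages of $(\operatorname{tr}kG)^2$ and $\operatorname{tr}(kGkG)$ are, respectively,

$$D^{-2}\big((\operatorname{tr}G)^2+\tfrac13\delta^2|y|^2\,\Theta_t\big)\qquad\text{and}\qquad D^{-2}\big(\operatorname{tr}(G^2)+\tfrac13\delta^2|y|^2\,\Lambda_t\big),$$

where

$$\Theta_t=\sum_i(\operatorname{tr}S_{t,i}G)^2,\qquad \Lambda_t=\sum_i\operatorname{tr}(S_{t,i}GS_{t,i}G).$$

Take the expectation of the identity $|q_t(\mu)|^2=|\mu|^4$ for a centred Gaussian vector $\mu$ with covariance $G$. The result is

$$\Theta_t+2\Lambda_t=(\operatorname{tr}G)^2+2\operatorname{tr}(G^2).$$

So $\Lambda_t=\text{const}-\frac12\Theta_t$.

Finally, $\Theta_t=|\sum_aG_a\,q_t(e_a)|^2$, and

$$q_t(e_1)=-q_t(e_3)=(1,0,0),\qquad q_t(e_2)=-q_t(e_4)=(\cos2t,\ \sin2t,\ 0).$$

Therefore

$$\Theta_t=\text{const}+2(G_1-G_3)(G_2-G_4)\cos2t .$$

The first two formulas follow, with

$$C=\frac{\delta^2}{48}\int_{Q_0}\frac{|y|^2\,(G_1-G_3)(G_2-G_4)}{\rho^2D^2}\,d\nu .$$

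This number is positive by Definition 3.1.1(4). ∎

## Section 5: Examples

### Example I: Spheres

Let $n\ge11$. View $S^n$ as the unit sphere in $\mathbf R^4\times\mathbf C^4\times\mathbf R^{n-11}$. Let $SO(4)$ act on the first factor and $T=U(1)^4$ on the second.

Consider the open set where the $\mathbf R^4$-component and all four complex coordinates are nonzero. It is equivariantly diffeomorphic to $S^3\times T\times B'$, where $\dim B'=n-7\ge4$.

Choose a coordinate ball in $B'$ with coordinates $u_j$, and let $\varphi_a$ be the angles on $T$. Over this ball take the metric $g_{S^3}+\sum du_j^2+\sum(\theta^a)^2$, where

$$\theta^1=d\varphi_1+u_1\,du_2,\qquad \theta^2=d\varphi_2+u_3\,du_4,\qquad \theta^3=d\varphi_3,\qquad \theta^4=d\varphi_4 .$$

Join it to the round metric by an invariant cut-off function equal to one over a smaller ball $B$. The result is an invariant metric $\hat g$ on $S^n$.

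Over $B$ we have $\Omega^1=du_1\wedge du_2$, $\Omega^2=du_3\wedge du_4$ and $\Omega^3=\Omega^4=0$. So $(S^n,\hat g)$ is admissible, and Theorem 3.2.1 gives the Main Theorem as stated in Section 1.

### Example II: Products with Nilmanifolds

Let $n\ge11$. Let $P$ be the Riemannian product of two three-dimensional Heisenberg manifolds and $n-9$ circles. Let $Z_1,Z_2$ be the unit central fields of the Heisenberg factors, and let $Z_3,Z_4$ be the unit fields of two of the circles.

The forms $\Omega^1,\Omega^2$ are nonzero and lie on orthogonal factors of the base, and $\Omega^3=\Omega^4=0$. So $S^3\times P$ is admissible. With $\beta=1$, the metrics and the conjugacies are analytic.

**Remark.** The conformal factor $\rho$ cannot be omitted. Take $n\ge12$ and $\varepsilon=0$ in this example. The proofs of Lemma 3.2.2 and Theorem 4.1 are unchanged, so the $g_t$ remain isospectral and nonisometric. But each now has a parallel vector field. Croke and Kleiner [CK] proved that such a metric is determined by the smooth conjugacy class of its geodesic flow. Thus the flows are conjugate for every $\varepsilon\in(0,1)$, and are not conjugate for $\varepsilon=0$.

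### Example III: The Main Example

Let $P$ be the product of four round three-spheres with radii $r_1=r_2<r_3=r_4$. Let $Z_a$ be the unit Hopf field of the $a$th factor.

The base is a product of four two-spheres, and $\Omega^a$ is $2/r_a$ times the area form of the $a$th one. Hence $G_a=8/r_a^2$, and $M=S^3\times P=SU(2)^5$ is admissible.

Take $\beta=1$. All the data are then analytic. As $\varepsilon,\delta\to0$, the family converges smoothly to the bi-invariant metric $\hat g$.

An isometry between connected open subsets of complete, simply connected, analytic Riemannian manifolds extends to a global isometry [KN, Ch. VI, §6]. By Corollary 4.2, no two of the metrics $g_t$, $0\le t\le\pi/2$, are globally isometric. So no two are anywhere locally isometric.

**Remark.** Admissibility is preserved when $P$ is multiplied by any closed connected Riemannian manifold. If we use a hyperbolic surface, the fundamental group has exponential growth, and the common geodesic flow has positive topological entropy [M].

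### Example IV: Pairs That Are Isospectral on All Forms

**5.1 Theorem.** *For every $n\ge3$ there are nonisometric analytic metrics $g_+$ and $g_-$ on a closed $n$-manifold that have the same $p$-form spectrum for all $p$ and admit an analytic conjugacy homotopic to the identity.*

*Proof of Theorem 5.1.* In each dimension at least two, every finite group is the full isometry group of a closed hyperbolic manifold [BL]. Choose such a manifold $(N,g_N)$ of dimension $n-1$ whose isometry group is generated by an element $\alpha$ of order three.

Let $M_\alpha$ be the quotient of $\mathbf R\times N$ by $(s,v)\mapsto(s+2\pi,\alpha v)$. Fix $\varepsilon\in(0,1)$, and define metrics on $M_\alpha$ by

$$g_\pm=\rho(s)\,ds^2+\psi(\pm s)\,g_N,\qquad \rho(s)=1+\varepsilon\cos s,\qquad \psi(s)=\frac{1+\varepsilon\cos s}{1+\varepsilon\sin s}.$$

The map $(s,v)\mapsto(-s,v)$ identifies $(M_\alpha,g_-)$ with $(M_{\alpha^{-1}},g_+)$.

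**The flows.** Let $H_N$ be the Hamiltonian of $N$. The Hamiltonians of $g_\pm$ are

$$\rho^{-1}\big(p_s^2+H_N\pm\varepsilon H_N\sin s\big).$$

Theorem 3.2.3 applies with $d=1$ and

$$L=p_s^2+H_N,\qquad (x,y)=(\cos s,\sin s),\qquad X_1=\partial_s,\qquad a=-a'=\varepsilon H_N .$$

**The spectra.** We use a transplantation, in the spirit of Bérard [B].

The map $\alpha^*$ acts orthogonally on each space of real harmonic forms on $N$, and on each eigenspace of real coexact forms. On each of these finite-dimensional spaces choose an orthogonal map $A$ with

$$A\alpha^*=(\alpha^{-1})^*A .$$

Such a map is obtained by reflecting every rotation plane of $\alpha^*$. Extend $A$ to exact eigenforms by $A\,d\eta=d\,A\eta$, for $\eta$ a coexact eigenform.

The resulting operator on forms is orthogonal, preserves degree, commutes with $d$, and satisfies the same relation with $\alpha^*$. It commutes with the Laplacian of $N$, so it preserves smoothness.

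A $p$-form on $M_\alpha$ can be written $\eta(s)+ds\wedge\xi(s)$. Here $\eta(s)$ and $\xi(s)$ are forms on $N$, with $\alpha^*\eta(s+2\pi)=\eta(s)$ and likewise for $\xi$. Applying $A$ for each $s$ gives a bijection onto the $p$-forms on $M_{\alpha^{-1}}$, and this bijection commutes with $d$.

For $g_+$, the squared norm of such a form is an integral of $\|\eta(s)\|^2$ and $\|\xi(s)\|^2$ against weights depending only on $s$ and $p$. So the bijection preserves norms. It therefore commutes with $d^*$ and intertwines the Hodge Laplacians.

**Nonisometry.** Write $g_+=dr^2+f(r)^2g_N$. Planes containing $\partial_r$ have curvature $K_1=-f''/f$. Planes tangent to $N$ have curvature $K_2=-(1+f'^2)/f^2$. The Ricci eigenvalues are $(n-1)K_1$ on $\partial_r$ and $K_1+(n-2)K_2$ on its orthogonal complement.

At a maximum of $f$ we have $K_1\ge0>K_2$. By analyticity, $K_1\ne K_2$ on a dense open set. There $\partial_r$ spans the only one-dimensional Ricci eigenspace, since $n\ge3$.

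Suppose that $\Psi:(M_\alpha,g_+)\to(M_{\alpha^{-1}},g_+)$ is an isometry. By continuity it preserves the line field $\mathbf R\partial_s$ everywhere, and so it maps fibres to fibres. It covers an isometry $\bar\Psi$ of the circle $(\mathbf R/2\pi\mathbf Z,\ \rho\,ds^2)$. Comparing volumes of fibres gives $\psi\circ\bar\Psi=\psi$.

The critical points of $\psi$ are the two solutions of $\sin s+\cos s=-\varepsilon$. One is the maximum and the other is the minimum, so $\bar\Psi$ fixes both.

One of the two arcs between these points contains $[-\pi/4,3\pi/4]$. This interval has more than half the total length. Indeed, $[\pi/4,3\pi/4]$ and $[5\pi/4,7\pi/4]$ have equal lengths, while $\rho>1$ on $[-\pi/4,\pi/4]$ and $\rho<1$ on $[3\pi/4,5\pi/4]$. So $\bar\Psi$ cannot exchange the two arcs, and it must be the identity.

It follows that $\Psi$ lifts to a map $(s,v)\mapsto(s,jv)$, where $j$ is an isometry of $N$ with $j\alpha=\alpha^{-1}j$. This is impossible in a cyclic group of order three. ∎

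## References

[AM] A. Abbondandolo and M. Mazzucchelli, *Length spectrum rigidity and flexibility of spheres of revolution with one equator*, arXiv:2601.16804.

[B] P. Bérard, *Transplantation et isospectralité I*, Math. Ann. 292 (1992), 547–559.

[BL] M. Belolipetsky and A. Lubotzky, *Finite groups and hyperbolic manifolds*, Invent. Math. 162 (2005), 459–472.

[C] C. Croke, *Rigidity for surfaces of non-positive curvature*, Comment. Math. Helv. 65 (1990), 150–169.

[CK] C. Croke and B. Kleiner, *Conjugacy and rigidity for manifolds with a parallel vector field*, J. Differential Geom. 39 (1994), 659–680.

[E] P. Eberlein, *Geometry of 2-step nilpotent groups with a left invariant metric*, Ann. Sci. École Norm. Sup. 27 (1994), 611–660.

[G1] C. Gordon, *Isospectral closed Riemannian manifolds which are not locally isometric, II*, Contemp. Math. 173 (1994), 121–131.

[G2] C. Gordon, *Isospectral deformations of metrics on spheres*, Invent. Math. 145 (2001), 317–331.

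[GK] V. Guillemin and D. Kazhdan, *Some inverse spectral results for negatively curved 2-manifolds*, Topology 19 (1980), 301–312.

[GM] C. Gordon and Y. Mao, *Geodesic conjugacy in two-step nilmanifolds*, arXiv:math/9503220.

[GMS] C. Gordon, Y. Mao and D. Schueth, *Symplectic rigidity of geodesic flows on two-step nilmanifolds*, Ann. Sci. École Norm. Sup. 30 (1997), 417–427.

[GS] C. Gordon and D. Schueth, *Isospectral potentials and conformally equivalent isospectral metrics on spheres, balls and Lie groups*, arXiv:math/0209380.

[GW] C. Gordon and E. Wilson, *Isospectral deformations of compact solvmanifolds*, J. Differential Geom. 19 (1984), 241–256.

[Gt1] R. Gornet, *The marked length spectrum versus the Laplace spectrum on forms on Riemannian nilmanifolds*, arXiv:dg-ga/9510001.

[Gt2] R. Gornet, *Continuous families of Riemannian manifolds, isospectral on functions but not on 1-forms*, arXiv:dg-ga/9702010.

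[HGDR] J. Hietarinta, B. Grammaticos, B. Dorizzi and A. Ramani, *Coupling-constant metamorphosis and duality between integrable Hamiltonian systems*, Phys. Rev. Lett. 53 (1984), 1707–1710.

[KN] S. Kobayashi and K. Nomizu, *Foundations of Differential Geometry*, Vol. I, Interscience, 1963.

[L] J. Lott, *Dimensional reduction and the long-time behavior of Ricci flow*, Comment. Math. Helv. 85 (2010), 485–534.

[M] A. Manning, *Topological entropy for geodesic flows*, Ann. of Math. 110 (1979), 567–573.

[O] J.-P. Otal, *Le spectre marqué des longueurs des surfaces à courbure négative*, Ann. of Math. 131 (1990), 151–162.

[P] V. K. Patodi, *Curvature and the fundamental solution of the heat operator*, J. Indian Math. Soc. 34 (1970), 269–285.

[S1] D. Schueth, *Continuous families of isospectral metrics on simply connected manifolds*, Ann. of Math. 149 (1999), 287–308.

[S2] D. Schueth, *Integrability of geodesic flows and isospectrality of Riemannian manifolds*, Math. Z. 260 (2008), 595–613.

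[W] A. Weinstein, *Fourier integral operators, quantization, and the spectra of Riemannian manifolds*, in Géométrie symplectique et physique mathématique, CNRS, Paris, 1975.

[Z1] S. Zelditch, *Isospectrality in the FIO category*, J. Differential Geom. 35 (1992), 689–710.

[Z2] S. Zelditch, *The inverse spectral problem*, arXiv:math/0402356.
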